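# Products of Pollicott–Ruelle resonant states: full support, linear independence and generic simplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weich proved that the generalized resonant states of a transitive Anosov flow have full support. We prove that the product of a nonzero generalized resonant state and a nonzero generalized coresonant state also has full support. Moreover, the products formed from two bases are linearly independent over the smooth functions on every open set. This holds in every dimension and for arbitrary vector bundles. We deduce that all invariant Ruelle distributions have full support, and that a generic transitive Anosov flow or diffeomorphism has only simple resonances.

## 1. Introduction

Let $\varphi_t$ be a topologically transitive $C^\infty$ Anosov flow on a closed connected manifold $M$, with generator $X$ and splitting $TM=\mathbb RX\oplus E_s\oplus E_u$. Let $E_u^*$ and $E_s^*$ be the annihilators of $\mathbb RX\oplus E_u$ and $\mathbb RX\oplus E_s$.

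A *lift* of $X$ to a smooth complex vector bundle $E$ is a linear operator on sections satisfying $\mathbf X(fu)=(Xf)u+f\mathbf Xu$. It determines smooth isomorphisms $A_t^E(z):E_z\to E_{\varphi_tz}$ such that
$$u(\varphi_tz)=A^E_t(z)\,(e^{t\mathbf X}u)(z).\tag{1}$$
For two bundles $E,F$ with arbitrary lifts, the spaces of *generalized resonant* and *coresonant states* are
$$\begin{aligned}
\operatorname{Res}_\lambda(E)&=\{u\in\mathcal D'(M;E):\operatorname{WF}(u)\subset E_u^*,\ (\mathbf X+\lambda)^ku=0\text{ for some }k\},\\
\operatorname{Res}^*_\mu(F)&=\{v\in\mathcal D'(M;F):\operatorname{WF}(v)\subset E_s^*,\ (\mathbf X-\mu)^kv=0\text{ for some }k\}.
\end{aligned}$$
They are finite dimensional and agree with the generalized eigenspaces on anisotropic Sobolev spaces [FS, DZ, DG]. The number $\lambda$ is a *resonance* if $\operatorname{Res}_\lambda\ne0$, and it is *simple* if $\dim\operatorname{Res}_\lambda=1$. Since $E_u^*\cap E_s^*=0$, the pointwise product $u\otimes v\in\mathcal D'(M;E\otimes F)$ is well defined.

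The *scalar case* is $\mathbf X=X+V$ with $V\in C^\infty(M;\mathbb C)$. The operator in [W] is $-i\mathbf X$ for such a lift.

### Previous results

* Weich [W] proved that $\operatorname{supp}u=M$ for every nonzero $u\in\operatorname{Res}_\lambda$ in the scalar case.
* Lefeuvre and Potrie [LP, Corollary 1.5] proved, for vector bundles, that a nonzero resonant state cannot vanish on an open piece of a strong stable leaf (an unstable leaf in their time convention). Their result concerns eigenvectors. For generalized states they suggest assuming that the derivatives $\mathbf X^ku$ vanish on the piece as well.
* Nonvanishing and support results for products are known in special situations. For the leading resonance the product is an equilibrium state [Hu]. On locally symmetric spaces there are results based on boundary values and pairing formulas [GHW, CDDP].
* Delarue [D] showed that every Anosov flow admits fully supported distributions, with wavefront sets in $E_u^*$ and $E_s^*$, whose product is zero. So full support of the factors does not settle the problem for products. He asks for further conditions that exclude such zero divisors.
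* Jézéquel [J] proved generic simplicity of resonances for expanding maps, and raised the question for Anosov diffeomorphisms and flows. Generic results about the resonance at zero on differential forms appear in [CDDP, HT].

### New results

**Theorem A.** *Let $u_1,\dots,u_k\in\bigoplus_\lambda\operatorname{Res}_\lambda(E)$ and $v_1,\dots,v_l\in\bigoplus_\mu\operatorname{Res}_\mu^*(F)$ be two families, each linearly independent over $\mathbb C$. Assume one of the following:*

1. *all $u_i$ lie in one space $\operatorname{Res}_\lambda(E)$, and all $v_j$ lie in one space $\operatorname{Res}^*_\mu(F)$;*
2. *the flow is topologically mixing.*

*Then for all $f_{ij}\in C^\infty(M)$,*
$$\operatorname{supp}\Big(\sum_{i,j}f_{ij}\,u_i\otimes v_j\Big)=\bigcup_{i,j}\operatorname{supp}f_{ij}.$$
*In particular, $\operatorname{supp}(u\otimes v)=M$ for all nonzero $u\in\operatorname{Res}_\lambda(E)$ and $v\in\operatorname{Res}_\mu^*(F)$.*

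Weich's theorem is the case $k=l=1$, $f_{11}=v_1=1$, with trivial line bundles.

The hypotheses cannot be dropped. For a nontransitive flow, the SRB measure of an attractor is a resonant density without full support. A transitive flow that is not mixing is a suspension with constant roof, say $1$. If $\tau$ is the suspension coordinate, then $1$ and $e^{2\pi i\tau}$ are resonant states that are dependent over $C^\infty(M)$.

A step in the proof extends the result of Lefeuvre and Potrie to generalized states, with no assumption on derivatives.

**Theorem B.** *If $u\in\operatorname{Res}_\lambda(E)$ vanishes on a nonempty open subset of a strong stable leaf, then $u=0$. For mixing flows the same holds for $u\in\bigoplus_\lambda\operatorname{Res}_\lambda(E)$.*

In the scalar case, let $\Pi_\lambda$ be the spectral projector onto $\operatorname{Res}_\lambda$. The *invariant Ruelle distribution* of [GHW] is $\mathcal T_\lambda(f)=\operatorname{tr}(f\Pi_\lambda)$.

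**Corollary C.** *In the scalar case, let $\lambda,\mu$ be resonances and let $U\subset M$ be open and nonempty.*

1. *$\operatorname{supp}\mathcal T_\lambda=M$.*
2. *The map $C_c^\infty(U)\ni f\mapsto\Pi_\mu f\Pi_\lambda\in\operatorname{Hom}(\operatorname{Res}_\lambda,\operatorname{Res}_\mu)$ is onto.*
3. *For some $\chi,\psi\in C_c^\infty(U)$, the meromorphically continued Laplace transform of $t\mapsto\mathcal T_\lambda(\chi\cdot\psi\circ\varphi_{-t})$ has a pole at $\mu-\lambda$.*
4. *If $\mathcal T_\lambda|_U$ is a measure, then $\lambda$ has maximal real part among the resonances.*

For $V=\operatorname{div}X$, the distribution $\mathcal T_0$ is the SRB measure. Part 3 then says that every resonance occurs in the SRB correlations of observables supported in any given open set.

**Theorem D.** *In each of the following spaces, with the $C^\infty$ topology, the elements all of whose resonances are simple form a dense $G_\delta$ set.*

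* *(a) The operators $X+V+q$, where $X$, $V$ and a nonempty open set $U$ are fixed, and $q$ is real, smooth and supported in $\overline U$.*
* *(b) The time changes $e^qX$, with $q$ as in (a).*
* *(c) The transitive Anosov vector fields on $M$; also the Anosov vector fields preserving a given smooth volume.*
* *(d) The contact forms with Anosov Reeb flow on a closed connected $3$-manifold.*
* *(e) The transitive Anosov diffeomorphisms of a closed connected manifold; also the Anosov diffeomorphisms preserving a given smooth volume.*

*In (b)–(e) the resonances are those of the action on functions, with $V=0$.*

This answers Jézéquel's question for transitive systems. We do not treat perturbations within the class of geodesic flows, or Reeb flows in dimension greater than three.

**Method.** In the hyperbolic setting of [CDDP], a product of states reduces to a tensor product of boundary values. We obtain a tensor product for a general flow as a limit. After rescaling near a periodic point, a relation between products converges to a relation between tensor products of restrictions to the stable and unstable leaves. Theorem B excludes such a relation.

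The use of leafwise restrictions follows [W, LP]. The rescaling is a version of Shilnikov's boundary value problem and of the inclination lemma. The genericity argument follows the scheme of [U, KZ, J].

## 2. Restriction to leaves

We use the following standard facts, and their analogues for the reversed flow.

**(H1)** Local strong stable leaves have smooth parametrizations that depend continuously on the base point in the $C^\infty$ topology ([HPS]; [W, Theorem 2]).

**(H2)** Locally there are homeomorphisms $\Theta(x,y)$ onto open subsets of $M$ such that each $\Theta_x=\Theta(x,\cdot)$ parametrizes a piece of a strong stable leaf. A smooth volume pulls back to $J(x,y)\,dx\,dy$, and both $\Theta_x$ and $J(x,\cdot)$ depend continuously on $x$ in $C^\infty$ ([dlL]; [W, Theorem 7]).

**(H3)** Periodic points are dense, and every weak stable leaf $\bigcup_tW^s(\varphi_tz)$ is dense. If the flow is mixing, every strong stable leaf $W^s(z)$ is dense [P].

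Let $\Gamma\subset T^*M'\setminus0$ be a closed cone. Call a smooth map $g:D\to M'$ *admissible for $\Gamma$* if $dg(\zeta)^T\xi\neq0$ whenever $(g(\zeta),\xi)\in\Gamma$. In that case $g^*w$ is defined for every distribution $w$ with $\operatorname{WF}(w)\subset\Gamma$. This pullback obeys the usual rules for composition and for multiplication by smooth functions [Hö, §8.2].

**Lemma 1.** *Suppose that $\operatorname{WF}(w)\subset\Gamma$, that $g$ is admissible, that $g_n\to g$ in $C^\infty_{\rm loc}$, and that $\psi_n\to\psi$ in $C_c^\infty(D)$. Then $g_n$ is admissible on any given relatively compact open set for large $n$, and*
$$\langle g_n^*w,\psi_n\rangle\to\langle g^*w,\psi\rangle .$$

*Proof.* Admissibility follows from compactness. By a partition of unity, we may assume that the test functions are supported near one point $\zeta_0$, and work in coordinates.

Choose a cutoff $\chi$ equal to $1$ near $g(\zeta_0)$ and a closed cone $\mathcal C$ with two properties: $\widehat{\chi w}$ decreases rapidly outside $\mathcal C$, and $|dg(\zeta)^T\xi|\ge2c|\xi|$ for $\xi\in\mathcal C$ and $\zeta$ near $\zeta_0$, where $c>0$. For large $n$, the map $g_n$ satisfies the same bound with constant $c$. As in the proof of [Hö, Theorem 8.2.4],
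$$\langle g_n^*w,\psi_n\rangle=(2\pi)^{-\dim M'}\int\widehat{\chi w}(\xi)\Big(\int e^{i\langle g_n(\zeta),\xi\rangle}\psi_n(\zeta)\,d\zeta\Big)d\xi .$$
The inner integral is uniformly bounded. By integration by parts it decreases rapidly in $\mathcal C$, uniformly in $n$. Since $\widehat{\chi w}$ grows at most polynomially, dominated convergence applies. ∎

The lemma applies componentwise to sections and to differential forms.

Strong stable leaves are admissible for $E_u^*\setminus 0$. If $\operatorname{WF}(u)\subset E_u^*$ and $\psi$ has small support, then
$$\langle u,\psi\,\mathrm{vol}\rangle=\int\big\langle\Theta_x^*u,\,(\psi\circ\Theta_x)J(x,\cdot)\big\rangle\,dx.\tag{2}$$
This is [LP, Lemma 3.8]. To check it, write $\chi u$ by Fourier inversion and use (H2). The majorant in the proof of Lemma 1 is uniform in $x$, so Fubini's theorem applies. In particular, if $u$ vanishes on every strong stable leaf, then $u=0$.

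**Proof of Theorem B.** Suppose that $u\neq0$ vanishes near $z$ in $W^s(z)$. Choose a finite dimensional $\mathbf X$-invariant subspace $\mathcal U\subset\bigoplus_\lambda\operatorname{Res}_\lambda(E)$ containing $u$, and fix a norm on it. Applying Lemma 1 and (H1) to a basis of $\mathcal U$ gives:

$(*)$ If $w_n\to w$ in $\mathcal U$, $z_n\to z'$ in $M$, and $w_n$ vanishes on the unit ball about $z_n$ in $W^s(z_n)$, then $w$ vanishes near $z'$ in $W^s(z')$.

Put $u_t=e^{t\mathbf X}u/\|e^{t\mathbf X}u\|$. By (1), $u_t$ vanishes on a ball about $\varphi_{-t}z$ in its strong stable leaf, and the radius of this ball tends to infinity as $t\to+\infty$. Choose $t_n\to+\infty$ such that
$$\varphi_{-t_n}z\to z_\infty,\qquad u_{t_n}\to u_\infty,\qquad\|u_\infty\|=1.$$
Each point of $W^s(z_\infty)$ is a limit of points of $W^s(\varphi_{-t_n}z)$ at bounded leaf distance from $\varphi_{-t_n}z$. By $(*)$, $u_\infty$ vanishes on all of $W^s(z_\infty)$.

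If the flow is mixing, this leaf is dense. If instead $u\in\operatorname{Res}_\lambda(E)$, then
$$e^{t\mathbf X}u=e^{-\lambda t}\sum_j\frac{t^j}{j!}(\mathbf X+\lambda)^ju .$$
Hence $u_\infty$ is a multiple of the last nonzero vector $(\mathbf X+\lambda)^ju$, and so it is an eigenvector. By (1), it vanishes on $W^s(\varphi_tz_\infty)$ for every $t$, and the union of these leaves is dense.

In both cases, $(*)$ shows that $u_\infty$ vanishes on every strong stable leaf. Then (2) gives $u_\infty=0$, a contradiction. ∎

Reversing time gives the same statement for coresonant states and strong unstable leaves.

## 3. Rescaling at a periodic point

**Lemma 2.** *Let $\varphi_T(p)=p$ with $T>0$. There are open balls $D_s\subset E_s(p)$ and $D_u\subset E_u(p)$, parametrizations $\sigma_s:D_s\to W^s(p)$ and $\sigma_u:D_u\to W^u(p)$ of neighbourhoods of $p$ in these leaves, a number $\theta\in(0,1)$, and smooth maps $c_n:D=D_s\times D_u\to M$ with the following properties.*

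1. *In a chart centred at $p$, $\|c_n\|_{C^m(D)}\le C_m\theta^n$ for every $m$.*
2. *The maps $a_n=\varphi_{-nT}\circ c_n$ and $b_n=\varphi_{nT}\circ c_n$ satisfy*
$$a_n(y,x)\to\sigma_s(y),\qquad b_n(y,x)\to\sigma_u(x)\qquad\text{in }C^\infty_{\rm loc}(D).$$

*Proof.* Take a chart centred at $p$ with values in $E_s(p)\oplus\mathbb RX(p)\oplus E_u(p)$, whose differential at $p$ is the identity. Write
$$\varphi_T(z)=Lz+h(z),\qquad L=L_s\oplus1\oplus L_u,\qquad h(0)=0,\quad dh(0)=0.$$
Choose norms with $\|L_s\|,\|L_u^{-1}\|\le\rho<1$, use the maximum norm on the direct sum, and fix $\theta\in(\rho,1)$. On sequences $\mathbf z=(z_k)_{|k|\le n}$ use the norm
$$\|\mathbf z\|=\max_k|z_k|/\omega_k,\qquad\omega_k=\theta^{\,n-|k|}.$$

Consider first the linear problem
$$z_{k+1}=Lz_k+e_k\quad(-n\le k<n),\qquad z^s_{-n}=y,\quad z^0_0=0,\quad z_n^u=x.$$
Its unique solution $\mathbf z=P_n(y,x)+K_n\mathbf e$ is
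$$\begin{aligned}
z_k^s&=L_s^{k+n}y+\sum_{-n\le j<k}L_s^{k-1-j}e_j^s,\\
z_k^u&=L_u^{k-n}x-\sum_{k\le j<n}L_u^{k-1-j}e_j^u,\\
z_k^0&=\sum_{0\le j<k}e_j^0-\sum_{k\le j<0}e_j^0 .
\end{aligned}$$
Since $\rho^{n\pm k}\le\omega_k$, we have $\|P_n\|\le1$. In the first two sums $\omega_j\le\theta^{-|j-k|}\omega_k$, and in the last line $\omega_j=\theta^{|j-k|}\omega_k$. Summing geometric series with ratios $\rho/\theta$ and $\theta$ gives $\|K_n\|\le C$, with $C$ independent of $n$.

Let $G_n(\mathbf z)=(h(z_k))_k$. Since $\omega_k\le1$, on a small ball of fixed radius we have
$$\|dG_n(\mathbf z)\|\le C\|\mathbf z\|,\qquad\|d^mG_n(\mathbf z)\|\le C_m\quad(m\ge1),$$
uniformly in $n$. Hence there is $\delta>0$, independent of $n$, such that for $|x|,|y|<\delta$ the map
$$\mathbf z\mapsto P_n(y,x)+K_nG_n(\mathbf z)$$
is a $\frac12$-contraction of the closed ball of radius $2\delta$. Its fixed point is an orbit segment of $\varphi_T$, and it depends smoothly on $(y,x)$. Differentiating the fixed point equation and using $\|(1-K_ndG_n)^{-1}\|\le2$, we obtain by induction
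$$|\partial^\beta z_k(y,x)|\le C_\beta\,\omega_k\tag{3}$$
for every multi-index $\beta$, uniformly in $n$ and $k$.

Set $c_n=z_0$, so that $a_n=z_{-n}$ and $b_n=z_n$. Estimate (3) gives property 1, and it bounds $a_n$ and $b_n$ in every $C^m$.

Any accumulation point $z'$ of $a_n(y,x)$ has stable coordinate $y$ and satisfies $|\varphi_{jT}(z')|\le2\delta\theta^j$ for all $j\ge0$. For small $\delta$, the strong stable manifold theorem [HPS] places $z'$ on the local strong stable leaf of $p$. This leaf is a graph $\sigma_s$ over the stable coordinate, so $z'=\sigma_s(y)$. Thus $a_n(y,x)\to\sigma_s(y)$ pointwise, and the uniform bounds give convergence in $C^\infty_{\rm loc}$. The same argument in backward time applies to $b_n$. ∎

## 4. Proof of Theorem A

The inclusion $\subset$ is clear. For the converse, suppose that
$$\sum_{i,j}f_{ij}\,u_i\otimes v_j=0\quad\text{on an open set }U,\tag{4}$$
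and that some $f_{ij}$ does not vanish identically on $U$. We derive a contradiction.

After adding states with zero coefficients, we may assume that $(u_i)$ and $(v_j)$ are bases of finite dimensional $\mathbf X$-invariant spaces $\mathcal U$ and $\mathcal V$. Under hypothesis 1, we take these inside $\operatorname{Res}_\lambda(E)$ and $\operatorname{Res}^*_\mu(F)$.

Identify $\mathcal W=\mathcal U\otimes\mathcal V$ with the span of the distributions $u_i\boxtimes v_j$ on $M\times M$, and fix a norm on it. Define
$$\mathbf f:U\to\mathcal W,\quad\mathbf f(z)=\sum_{i,j}f_{ij}(z)\,u_i\boxtimes v_j,\qquad Q=\mathbf X\otimes1-1\otimes\mathbf X\in\operatorname{End}(\mathcal W).$$

**Step 1: choice of the periodic point.** Write $\mathcal W=\bigoplus_{r\in\mathbb R}\mathcal W_r$, where $\mathcal W_r$ is the sum of the generalized eigenspaces of $Q$ whose eigenvalues have real part $r$. Let $r$ be the largest number such that the component $\mathbf f_r$ does not vanish identically on $U$. By (H3), there is a periodic point $p\in U$ with $\mathbf f_r(p)\neq0$. Let $T$ be its period, and take $a_n,b_n,c_n$ from Lemma 2. For large $n$ we have $c_n(D)\subset U$.

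Let $d=\dim\mathcal W$. The map $\mathbf f$ takes values in $\bigoplus_{r'\le r}\mathcal W_{r'}$. The Jordan form of $Q$ and Lemma 2(1) therefore give
$$\|e^{nTQ}\mathbf f(p)\|\ge c\,n^{-d}e^{rnT},\qquad
\big\|e^{nTQ}\big(\mathbf f\circ c_n-\mathbf f(p)\big)\big\|_{C^m(D)}\le C_m\,n^de^{rnT}\theta^n .$$
Consequently, along a subsequence,
$$\mathbf f^n:=\frac{e^{nTQ}(\mathbf f\circ c_n)}{\|e^{nTQ}\mathbf f(p)\|}\longrightarrow\gamma\quad\text{in }C^\infty(D;\mathcal W),\tag{5}$$
where $\gamma\in\mathcal W$ is a constant of norm $1$. Denote the coordinates of $\mathbf f^n$ and $\gamma$ by $f^n_{ij}$ and $\gamma_{ij}$.

**Step 2: rescaling the relation.** By [Hö, Theorem 8.2.9], every element of $\mathcal W$ has wavefront set in
$$\Gamma=(E_u^*\times E_s^*)\setminus0\subset T^*(M\times M).$$
The map $g(y,x)=(\sigma_s(y),\sigma_u(x))$ is admissible for $\Gamma$, and $g_n=(a_n,b_n)$ converges to $g$. Fix an open set $D'\Subset D$. For large $n$, the map $g_n$ is admissible on $D'$.

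Let $\Delta:M\to M\times M$ be the diagonal map, so that $u\otimes v=\Delta^*(u\boxtimes v)$. We have
$$\Delta\circ c_n=(\varphi_{nT}\times\varphi_{-nT})\circ g_n .$$
The cone $\Gamma$ is invariant under $\varphi_t\times\varphi_{-t}$. Hence $\Delta\circ c_n$ is admissible for $\Gamma$ on $D'$, and $c_n^*(u\otimes v)$ is defined there. By (1),
$$c_n^*(u\otimes v)=\big(A^E_{nT}(a_n)\otimes A^F_{-nT}(b_n)\big)\,g_n^*\big(e^{nTQ}(u\boxtimes v)\big)$$
for $u\in\mathcal U$ and $v\in\mathcal V$.

The first factor on the right is a smooth bundle isomorphism that does not depend on $u$ or $v$. We can therefore pull (4) back by $c_n$ and cancel this factor, without any estimate on it. After dividing by $\|e^{nTQ}\mathbf f(p)\|$, we obtain
$$\sum_{i,j}f^n_{ij}\;g_n^*(u_i\boxtimes v_j)=0\quad\text{on }D'.$$

**Step 3: the limit.** Trivialize $E$ and $F$ over the chart at $p$. By (5) and Lemma 1, we may pass to the limit. Since $D'$ was arbitrary,
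$$\sum_{i,j}\gamma_{ij}\,(\sigma_s^*u_i)\boxtimes(\sigma_u^*v_j)=0\quad\text{on }D_s\times D_u.\tag{6}$$
By Theorem B, the distributions $\sigma_s^*u_i$ are linearly independent, and so are the $\sigma_u^*v_j$. Choose test sections dual to each of these two families. Evaluating (6) on their tensor products gives $\gamma_{ij}=0$ for all $i,j$. This contradicts $\|\gamma\|=1$. ∎

## 5. Proof of Corollary C

From now on $\mathbf X=X+V$. Coresonant states are taken in the density bundle, with the lift $-\mathbf X^T$. We recall the following facts from [FS, DZ, DG].

The resolvent $R(z)=(\mathbf X+z)^{-1}$ continues meromorphically to $\mathbb C$. Its residue at a resonance $\lambda$ is
$$\Pi_\lambda=\sum_iu_i\langle\,\cdot\,,v_i\rangle,$$
where $(u_i)$ and $(v_i)$ are dual bases of $\operatorname{Res}_\lambda$ and $\operatorname{Res}^*_\lambda$ for the pairing $\langle u,v\rangle=\int_Muv$.

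If $\operatorname{WF}(u)\subset E_u^*$ and $\operatorname{WF}(v)\subset E_s^*$, then $u$ lies in the anisotropic spaces of sufficiently high order, and $v$ lies in their duals. The function $\langle R(z)u,v\rangle$ is then the meromorphic continuation of the Laplace transform of $\langle e^{-t\mathbf X}u,v\rangle$.

*Part 1.* We have $\mathcal T_\lambda=\sum_iu_iv_i$, so Theorem A applies.

*Part 2.* Let $(v_j')$ be a basis of $\operatorname{Res}^*_\mu$. The matrix entries of $\Pi_\mu f\Pi_\lambda$ are $\int fu_iv'_j$. A nonzero functional annihilating all these matrices would give a nontrivial relation $\sum\gamma_{ij}u_iv_j'=0$ on $U$. Theorem A excludes this.

*Part 3.* Let $N=(\mathbf X+\lambda)|_{\operatorname{Res}_\lambda}$, which is nilpotent. Since $(\psi\circ\varphi_{-t})u=e^{-t\mathbf X}(\psi\,e^{t\mathbf X}u)$, the Laplace transform in question is the finite sum
$$\sum_{i}\sum_{k\ge0}\frac{(-\partial_z)^k}{k!}\big\langle R(z+\lambda)(\psi N^ku_i),\chi v_i\big\rangle .$$
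Derivatives have no residues. The residue at $z=\mu-\lambda$ is therefore $\operatorname{tr}(\Pi_\lambda\chi\Pi_\mu\psi\Pi_\lambda)$. By part 2, the maps $\Pi_\lambda\chi\Pi_\mu$ and $\Pi_\mu\psi\Pi_\lambda$ can be prescribed freely, so this trace can be made nonzero.

*Part 4.* If $\mathcal T_\lambda|_U$ is a measure, the correlation functions in part 3 are bounded. Their Laplace transforms are then holomorphic in $\operatorname{Re}z>0$. Hence $\operatorname{Re}\mu\le\operatorname{Re}\lambda$ for every resonance $\mu$. ∎

## 6. Proof of Theorem D

### 6.1. A splitting criterion

We perturb either the potential, with $X$ fixed, or the vector field, with $V=0$. Let $B\subset\mathbb C$ be a closed disc with no resonance on its boundary. We use three known facts.

**(S1)** Under a $C^\infty$-small perturbation, $\partial B$ stays free of resonances and the total multiplicity in $B$ is constant.

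**(S2)** Let $\mathbf X_\varepsilon=\mathbf X+\varepsilon Y$, where $Y$ is a function or a real vector field. There are anisotropic spaces $\mathcal H_1\subset\mathcal H_0\subset\mathcal H_{-1}$, independent of small $\varepsilon$, such that $Y:\mathcal H_j\to\mathcal H_{j-1}$ is bounded for $j=0,1$. On each $\mathcal H_j$, the continued resolvent $R_\varepsilon(z)$ inverts $\mathbf X_\varepsilon+z$ on its maximal domain, and it is bounded uniformly for $z\in\partial B$ and small $\varepsilon$.

**(S3)** For a transitive Anosov flow with $V=0$, the resonance $0$ is simple [BL].

For potentials, (S1) and (S2) are bounded perturbation theory on a single space. For vector fields, see [GB] and also [CDDP, §4.1].

**Lemma 3.** *Let $\lambda$ be a resonance of multiplicity $m\ge2$, and let $B$ be a disc centred at $\lambda$ containing no other resonance. Let $\mathcal Y$ be a real vector space of perturbations such that the operators $\Pi_\lambda Y\Pi_\lambda$, $Y\in\mathcal Y$, span $\operatorname{End}(\operatorname{Res}_\lambda)$ over $\mathbb C$. Then, for some $Y\in\mathcal Y$ and arbitrarily small real $\varepsilon$, the operator $\mathbf X+\varepsilon Y$ has at least two distinct resonances in $B$.*

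*Proof.* Fix $Y\in\mathcal Y$ and put $\Pi(\varepsilon)=\frac1{2\pi i}\oint_{\partial B}R_\varepsilon(z)\,dz$. The identity $R_\varepsilon-R_0=-\varepsilon R_\varepsilon YR_0$ shows that $\Pi(\varepsilon)-\Pi_\lambda=O(\varepsilon)$ as a map $\mathcal H_1\to\mathcal H_0$. Together with (S1), this shows that
$$J_\varepsilon=\Pi(\varepsilon)\big(\Pi_\lambda\Pi(\varepsilon)|_{\operatorname{Res}_\lambda}\big)^{-1}$$
is an isomorphism from $\operatorname{Res}_\lambda$ onto the range of $\Pi(\varepsilon)$. It satisfies $\Pi_\lambda J_\varepsilon=1$, and $J_\varepsilon=1+O(\varepsilon)$ as a map into $\mathcal H_0$. With $N=(\mathbf X+\lambda)|_{\operatorname{Res}_\lambda}$, we get
$$M_\varepsilon:=J_\varepsilon^{-1}(\mathbf X_\varepsilon+\lambda)J_\varepsilon=\Pi_\lambda(\mathbf X_\varepsilon+\lambda)J_\varepsilon=N+\varepsilon\,\Pi_\lambda Y\Pi_\lambda+O(\varepsilon^2).$$

Suppose that the conclusion fails. Then, for each $Y$ and all small $\varepsilon$, the matrix $M_\varepsilon$ has only one eigenvalue. Hence $\mathfrak q(M_\varepsilon)=0$, where
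$$\mathfrak q(A)=\operatorname{tr}(A^2)-\tfrac1m(\operatorname{tr}A)^2 .$$
The term of order $\varepsilon$ gives $\operatorname{tr}(N\,\Pi_\lambda Y\Pi_\lambda)=0$ for all $Y\in\mathcal Y$. By the spanning hypothesis, $N=0$.

The term of order $\varepsilon^2$ now gives $\mathfrak q(\Pi_\lambda Y\Pi_\lambda)=0$ for all $Y\in\mathcal Y$. By polarization, $\mathfrak q$ vanishes on the complex span of these operators, which is $\operatorname{End}(\operatorname{Res}_\lambda)$. But $\mathfrak q=1-1/m\neq0$ on a projector of rank one. ∎

### 6.2. A variant of Theorem A for differentials

Contact perturbations and volume-preserving diffeomorphisms require one more independence statement.

**Lemma 4.** *Let $V=0$. Suppose that $X$ preserves a smooth volume, and use it to regard coresonant states as scalar distributions. Assume one of the following:*

* *the flow is mixing and $\lambda\ne0$;*
* *the flow is the suspension with roof $1$ of a transitive Anosov diffeomorphism of a connected manifold, and $\lambda\notin2\pi i\mathbb Z$.*

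*Let $\alpha$ be a smooth $1$-form with $\alpha(X)=1$, and let $(u_i)$, $(v_j)$ be bases of $\operatorname{Res}_\lambda$, $\operatorname{Res}^*_\lambda$. If constants $\gamma_{ij}$ satisfy*
$$\sum_{i,j}\gamma_{ij}\;\alpha\wedge\big(du_i\wedge dv_j+2(Xu_i)v_j\,d\alpha\big)=0\tag{7}$$
*on a nonempty open set $U$, then all $\gamma_{ij}$ vanish.*

*Proof.* We first show that no nonzero $u\in\operatorname{Res}_\lambda$ is constant on an open piece of a strong stable leaf. Since $V=0$, the property of being locally constant on a leaf is preserved by the flow. It also passes to limits of distributions. So if such a $u$ existed, the proof of Theorem B would give an eigenvector $u_\infty\neq0$ that is constant on every strong stable leaf.

These constants define a function $\kappa$ on $M$. It is continuous by Lemma 1, it is not identically zero by (2), and it satisfies $\kappa\circ\varphi_t=e^{-\lambda t}\kappa$. In the mixing case the leaves are dense, so $\kappa$ is constant and $\lambda=0$. In the suspension case the leaves are dense in the fibres, so $\kappa\circ\varphi_1=\kappa$ and $e^\lambda=1$. Both conclusions were excluded.

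The same argument applies to coresonant states. Thus, at any periodic point, each of the families $d(\sigma_s^*u_i)$ and $d(\sigma_u^*v_j)$ is linearly independent.

Now suppose that $\gamma=\sum\gamma_{ij}u_i\boxtimes v_j\neq0$. Put $\eta=\iota_X(\alpha\wedge d\alpha)$. Contracting (7) with $X$ gives
$$\sum\gamma_{ij}\,du_i\wedge dv_j=\sum\gamma_{ij}\Big[\alpha\wedge\big((Xu_i)\,dv_j-(Xv_j)\,du_i\big)-2(Xu_i)v_j\,\eta\Big].$$
Choose a periodic point in $U$ and pull this identity back by $c_n$, as in Section 4. Let $\gamma^n=e^{nTQ}\gamma/\|e^{nTQ}\gamma\|$. Since $d$ and $X$ commute with the flow, we obtain
$$\begin{aligned}
\sum\gamma^n_{ij}\,a_n^*du_i\wedge b_n^*dv_j=\sum\gamma^n_{ij}\Big[&c_n^*\alpha\wedge\big(a_n^*(Xu_i)\,b_n^*dv_j-b_n^*(Xv_j)\,a_n^*du_i\big)\\&-2\,a_n^*(Xu_i)\,b_n^*v_j\;c_n^*\eta\Big].
\end{aligned}$$
Each product of an $a_n^*$ term and a $b_n^*$ term is the pullback by $g_n$ of a fixed distributional form with wavefront set in $\Gamma$. It therefore converges by Lemma 1. The smooth forms $\alpha$ and $\eta$ have positive degree, so $c_n^*\alpha$ and $c_n^*\eta$ tend to $0$ in $C^\infty$ by Lemma 2(1). Along a subsequence $\gamma^n\to\gamma^\infty\neq0$, and in the limit
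$$\sum\gamma^\infty_{ij}\;d(\sigma_s^*u_i)(y)\wedge d(\sigma_u^*v_j)(x)=0.$$
The forms $dy_k\wedge dx_l$ are linearly independent. So this is a nontrivial relation between tensor products of two independent families, which is impossible, as in (6). ∎

### 6.3. Splitting a multiple resonance in each class

We show that, in each class of Theorem D, a multiple resonance $\lambda$ splits under arbitrarily small perturbations within the class. By Lemma 3, it suffices to find a suitable space $\mathcal Y$ for which
$$\sum_{i,j}\gamma_{ij}\langle Yu_i,v_j\rangle=0\quad\text{for all }Y\in\mathcal Y\tag{8}$$
implies $\gamma=0$.

**(a)** Take $\mathcal Y=C_c^\infty(U;\mathbb R)$ and apply Corollary C(2).

**(b)** Denote the vector field being perturbed again by $X$. By (S3), $\lambda\neq0$, so $X$ is invertible on $\operatorname{Res}_\lambda$. Take $Y=qX$ with $q\in C_c^\infty(U;\mathbb R)$. By Corollary C(2), the operators
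$$\Pi_\lambda qX\Pi_\lambda=(\Pi_\lambda q\Pi_\lambda)\,X|_{\operatorname{Res}_\lambda}$$
span $\operatorname{End}(\operatorname{Res}_\lambda)$.

**(c)** The time changes in (b) settle the first class. If $X$ preserves a volume $\mathrm{vol}$, then $(1+\varepsilon q)X$ preserves $(1+\varepsilon q)^{-1}\mathrm{vol}$. By Moser's theorem, a diffeomorphism tending to the identity in $C^\infty$ as $\varepsilon\to0$ takes this volume to a constant multiple of $\mathrm{vol}$. Conjugating by it gives a $\mathrm{vol}$-preserving perturbation with the same resonances.

**(d)** Let $X$ be the Reeb field of $\alpha$. Its flow is mixing and preserves $\mathrm{vol}=\alpha\wedge d\alpha$, and $\lambda\neq0$ by (S3). For $q\in C^\infty(M;\mathbb R)$, the Reeb field of $\alpha/(1+\varepsilon q)$ is $X+\varepsilon Y_q$, where
$$Y_q=qX+Z_q,\qquad\alpha(Z_q)=0,\qquad\iota_{Z_q}d\alpha=(Xq)\alpha-dq .$$
We have $(Z_qu)\,\mathrm{vol}=du\wedge\alpha\wedge dq$ and $du\wedge d\alpha=(Xu)\,\mathrm{vol}$. Integration by parts gives
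$$\langle Y_qu,v\rangle=\int_Mq\;\alpha\wedge\big(du\wedge dv+2(Xu)v\,d\alpha\big).$$
For $\mathcal Y=\{Y_q\}$, condition (8) is therefore (7), and Lemma 4 gives $\gamma=0$.

**(e)** Let $f:\Sigma\to\Sigma$ be a transitive Anosov diffeomorphism. Its resonances are the nonzero eigenvalues of $u\mapsto u\circ f^{-1}$ on distributions whose wavefront set annihilates $E_u$. Consider the suspension
$$M=(\Sigma\times\mathbb R)/\big((z,\tau+1)\sim(fz,\tau)\big),\qquad X=\partial_\tau .$$
Restriction to $\tau=0$ identifies $\operatorname{Res}_\lambda$ with the generalized eigenspace of $f$ for the eigenvalue $e^\lambda$. By (S3), a multiple resonance satisfies $\lambda\notin2\pi i\mathbb Z$.

Let $\mathcal Y$ be the real span of the fields $\beta(\tau)W$, where $\beta\in C_c^\infty(0,1)$ and $W$ is a vector field on $\Sigma$. For $Y\in\mathcal Y$, the field $X+\varepsilon Y$ has return time $1$. It is thus smoothly conjugate to the suspension of its return map, and this map tends to $f$ in $C^\infty$ as $\varepsilon\to0$.

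Condition (8) says that
$$\sum\gamma_{ij}\,[du_i]\otimes v_j=0\quad\text{on }\Sigma\times(0,1).$$
Here $[du_i]$ is the class of $du_i$ in the complexification $E$ of $T^*M/\mathbb R\,d\tau$. For the lift given by the Lie derivative, $[du_i]\in\operatorname{Res}_\lambda(E)$. These classes are linearly independent. Indeed, $[du]=0$ means that $u$ depends only on $\tau\in\mathbb R/\mathbb Z$, and then $(\partial_\tau+\lambda)^ku=0$ forces $u=0$. Theorem A now gives $\gamma=0$.

If $f$ preserves a volume $\mathrm{vol}_\Sigma$, we allow only divergence-free fields $W$, so that the return maps preserve $\mathrm{vol}_\Sigma$. Fix a coordinate ball $U_0\subset\Sigma$. Each compactly supported form $\nu$ of degree $\dim\Sigma-2$ on $U_0$ defines such a field by $\iota_W\mathrm{vol}_\Sigma=d\nu$. Integrating by parts in (8) gives
$$\sum\gamma_{ij}\int\beta(\tau)\,d\tau\wedge du_i\wedge dv_j\wedge\nu=0$$
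for all $\beta$ and $\nu$. This is (7) on $U_0\times(0,1)$ with $\alpha=d\tau$. Lemma 4 gives $\gamma=0$.

### 6.4. Conclusion

Each space in Theorem D is an open subset of a completely metrizable space, and hence a Baire space. Openness of transitivity follows from structural stability. Fact (S1) also applies in case (e), because the suspension of a small perturbation of $f$ is smoothly conjugate to a small perturbation of the suspension of $f$.

For $R\in\mathbb N$, let $\mathcal O_R$ be the set of elements whose resonances with $|\lambda|\le R$ are all simple. In case (e), we use the resonances of the suspension. The set $\mathcal O_R$ is open by (S1).

To prove density, let $\mathcal O$ be a nonempty open set. After shrinking it, there is $R'>R$ such that no element of $\mathcal O$ has a resonance on $|\lambda|=R'$, and the total multiplicity in $|\lambda|<R'$ is constant on $\mathcal O$. Choose an element of $\mathcal O$ with the largest number of distinct resonances in this disc.

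If one of these resonances were multiple, Section 6.3 would split it by a perturbation within $\mathcal O$, while the other resonances would persist by (S1). This contradicts maximality. So $\mathcal O$ meets $\mathcal O_R$.

Thus every $\mathcal O_R$ is open and dense, and $\bigcap_R\mathcal O_R$ is the required dense $G_\delta$ set. ∎

## References

[BL] O. Butterley, C. Liverani, *Smooth Anosov flows: correlation spectra and stability*, J. Mod. Dyn. 1 (2007), 301–322.

[CDDP] M. Cekić, B. Delarue, S. Dyatlov, G. P. Paternain, *The Ruelle zeta function at zero for nearly hyperbolic 3-manifolds*, Invent. Math. 229 (2022), 303–394.

[D] B. Delarue, *Distributional zero divisors with full support*, arXiv:2608.24788.

[dlL] R. de la Llave, *Remarks on Sobolev regularity in Anosov systems*, Ergodic Theory Dynam. Systems 21 (2001), 1139–1180.

[DG] S. Dyatlov, C. Guillarmou, *Pollicott–Ruelle resonances for open systems*, Ann. Henri Poincaré 17 (2016), 3089–3146.

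[DZ] S. Dyatlov, M. Zworski, *Dynamical zeta functions for Anosov flows via microlocal analysis*, Ann. Sci. Éc. Norm. Supér. 49 (2016), 543–577.

[FS] F. Faure, J. Sjöstrand, *Upper bound on the density of Ruelle resonances for Anosov flows*, Comm. Math. Phys. 308 (2011), 325–364.

[GB] Y. Guedes Bonthonneau, *Perturbation of Ruelle resonances and Faure–Sjöstrand anisotropic space*, Rev. Un. Mat. Argentina 61 (2020), 63–72.

[GHW] C. Guillarmou, J. Hilgert, T. Weich, *High frequency limits for invariant Ruelle densities*, Ann. H. Lebesgue 4 (2021), 81–119.

[HPS] M. Hirsch, C. Pugh, M. Shub, *Invariant Manifolds*, Lecture Notes in Math. 583, Springer, 1977.

[Hö] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, 2nd ed., Springer, 1990.

[Hu] T. Humbert, *Critical axis of Ruelle resonances for Anosov flow with a potential*, arXiv:2402.04948.

[HT] T. Humbert, Z. Tao, *Generic twisted Pollicott–Ruelle resonances and zeta function at zero*, arXiv:2602.12166.

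[J] M. Jézéquel, *Properties of resonant states for generic smooth expanding maps*, arXiv:2607.25686.

[KZ] F. Klopp, M. Zworski, *Generic simplicity of resonances*, Helv. Phys. Acta 68 (1995), 531–538.

[LP] T. Lefeuvre, R. Potrie, *Propagation of regularity along unstable manifolds*, arXiv:2602.14558.

[P] J. F. Plante, *Anosov flows*, Amer. J. Math. 94 (1972), 729–754.

[U] K. Uhlenbeck, *Generic properties of eigenfunctions*, Amer. J. Math. 98 (1976), 1059–1078.

[W] T. Weich, *On the support of Pollicott–Ruelle resonant states for Anosov flows*, Ann. Henri Poincaré 18 (2017), 37–52; arXiv:1511.08338.
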